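\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,enumitem,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\AAA}{\mathcal A}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\poly}{\operatorname{poly}}
\DeclareMathOperator*{\E}{\mathbb E}

\title{The Price of Making a Linear Sketch Robust:\\ Tight Bounds With and Without Advice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sadigurschi, Shechner, and Stemmer showed that a linear streaming algorithm with space $s$ can be made robust against an adaptive adversary in space $\approx\eta s^2$, provided that it receives one bit of advice about the stream after every $\eta$ queries. We show that the advice can be removed, and we determine the worst-case cost of robustness up to polylogarithmic factors.
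\begin{itemize}
\item Every linear streaming algorithm for a real valued function can be made adversarially robust in space $\approx s^{5/2}$, with no advice and no loss in accuracy. The number of queries enters only polylogarithmically.
\item For $T$ queries and any advice rate $1\le\eta\le\infty$, the optimal bound is $\approx s\cdot\min\{\sqrt T,\eta s,s^{3/2}\}$. The lower bound is unconditional and applies to all algorithms.
\end{itemize}
We also show that the linearity hypothesis cannot be dropped, even if advice is given after every query.
\end{abstract}

\section{Introduction}

A streaming algorithm reads updates $x_1,\dots,x_m$ from a domain $X$ and uses a small memory to track a function $g:X^*\to\mathbb R$. It is an \emph{oblivious} algorithm with accuracy $\alpha$ and failure probability $\beta$ if, for each fixed stream, with probability at least $1-\beta$ its response at every time $i$ lies in $(1\pm\alpha)\,g(x_1,\dots,x_i)$. The standard algorithms for turnstile streams, in which items are both inserted and deleted, are \emph{linear}: once the random seed is fixed, the state reached on a concatenation of two streams is the sum of the states reached on each of them.

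The oblivious guarantee is void when the updates depend on earlier responses. We ask how much space it takes, in general, to restore it for a linear algorithm.

\subsection{The Adversarial Model and the Advice Model}

In the \emph{plain adversarial model}~\cite{BJWY22}, an adversary chooses the updates one at a time and may query the algorithm after at most $T$ of them. It sees each response before it continues. A \emph{robust} algorithm must answer all the queries accurately with probability $1-\beta$, against every adversary. Hassidim et al.~\cite{HKMMS22} used differential privacy to turn any oblivious algorithm with space $s$ into a robust one with space $\approx s\sqrt T$. Kaplan et al.~\cite{KMNS21} showed that a polynomial dependence on $T$ is necessary in general.

Sadigurschi, Shechner, and Stemmer~\cite{SSS23} introduced \emph{adversarial streaming with advice} (ASA). Here, after responding to every $\eta$th query, the algorithm names an arbitrary predicate and learns its value on the stream so far. We write $\eta=\infty$ for the plain model. Their main result for this model is the following.

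\begin{theorem}[\cite{SSS23}, informal]\label{thm:SSS}
A linear oblivious algorithm for $g$ with space $s$ yields a robust algorithm for $g$ in the ASA model with rate $\eta$ and space $\approx\eta s^2$.
\end{theorem}

Throughout, $\approx$ and $\tilde O$ hide factors that are polylogarithmic in $s$, $m$, $1/\alpha$ and $1/\beta$.

Recently, Gribelyuk et al.\ obtained robust turnstile algorithms with polylogarithmic space, and no advice, for $F_2$~\cite{GLWYZ26a,GLLMWYZ26} and for $F_p$ with $0\le p\le2$ and several related functions~\cite{GLWYZ26b}. Their general transformations need geometric structure and lose accuracy. For functions with an approximate triangle inequality on a domain of size $n$, they pay a factor $n^{1/C}$ in space and $2^{O(C)}$ in approximation~\cite{GLWYZ26a}. For norms, their weak equivalence theorem turns a sketch of size $s$ with gap $D$ into a robust $O(sD)$-approximation in space $\poly(s,\log n)$~\cite{GLWYZ26b}. To our knowledge, no bound of the form $\poly(s,\log m)$ was known for arbitrary linear algorithms in the plain model.

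\subsection{Our Results}

\subsubsection{Robustness without Advice}

Our first result removes the advice from Theorem~\ref{thm:SSS}.

\begin{theorem}[informal version of Theorem~\ref{thm:upper}]\label{thm:upperIntro}
A linear oblivious algorithm for $g$ with space $s$ yields a robust algorithm for $g$ in the plain adversarial model, with the same accuracy and with space $O(s^{5/2}\log^8(Ts/\beta))$.
\end{theorem}

Thus every real valued function that has a linear sketch of polylogarithmic size has a robust algorithm with polylogarithmic space. The theorem also applies to larger sketches. For example, for constants $p>2$ and $\alpha>0$ and $m=\poly(n)$, the $F_p$ sketch of size $\tilde O(n^{1-2/p})$~\cite{AKO11} gives a robust turnstile algorithm with space $\tilde O(n^{5/2-5/p})$, which is sublinear for $p<10/3$. The transformation is efficient in space only: its running time is exponential in $s$.

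The idea is as follows. A copy of the sketch that is started in the middle of the stream lacks only $s$ bits, namely its state on the prefix that it missed. The algorithm of~\cite{SSS23} obtains these bits as advice. We let each copy \emph{learn} them, by running multiplicative weights over all $2^s$ candidates. A pool of such copies needs only $\tilde O(s)$ corrections, however many copies it has. Differential privacy lets $\tilde O(\sqrt s)$ copies withstand that many corrections, and each copy records $s$ bits per correction. This gives $\sqrt s\cdot s\cdot s$.

The corrections come from a chain of pools, in which neighbors that disagree are moved towards each other. Such a chain, with its shared potential function, was used by Gribelyuk et al.~\cite{GLLMWYZ26} to reweight samples in adaptive data analysis. Letting a fresh sketch learn about the missed prefix goes back to~\cite{GLWYZ26a}. Our additions are the learner over sketch states, which needs no structure in $g$, and an amortized analysis in which worn-out pools are replaced.

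\subsubsection{Negative Results for the ASA Model}

The exponent $5/2$ turns out to be optimal, as do the two earlier bounds in their respective ranges.

\begin{theorem}[informal version of Theorem~\ref{thm:lower}]\label{thm:lowerIntro}
For every large $s$ there is a real valued turnstile problem, with stream length $\poly(s)$, that has a linear oblivious algorithm with space $s$ and the following property. For all $T$ and all $\eta\in\N\cup\{\infty\}$, every robust algorithm for it in the ASA model needs space
\[
\Omega\left(s\cdot\min\{\sqrt T,\ \eta s,\ s^{3/2}\}\,/\log^8 s\right).
\]
\end{theorem}

The three terms are matched by~\cite{HKMMS22}, by Theorem~\ref{thm:SSS}, and by Theorem~\ref{thm:upperIntro}. (The first two assume polynomially bounded responses, which our hard problem has.) So the worst-case cost of making a linear algorithm robust is
\[
\tilde\Theta\left(s\cdot\min\{\sqrt T,\ \eta s,\ s^{3/2}\}\right)
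\]
over the whole range of parameters. In particular, for many queries, Theorem~\ref{thm:SSS} is tight when $\eta\le\sqrt s$, and rarer advice does not help in the worst case.

As in~\cite{HU14,SU15,KMNS21}, the adversary runs a fingerprinting attack on many users, and encrypts the data of each user with a separate key. The attack neutralizes $k$ known keys in about $k^2$ queries. An algorithm can store a key at the outset, which costs about $s$ bits, or receive it as advice, which takes about $\eta s$ queries. It can also learn a key from the ciphertexts, and this is the main difficulty. We generate the ciphertexts from a binary tree of random matrices. At every time scale, this forces the algorithm to spend about $s^2$ bits of memory for each user that it learns to decrypt.

\paragraph{A negative result for non-linear algorithms.}
The remaining hypothesis of Theorems~\ref{thm:SSS} and~\ref{thm:upperIntro} is linearity. Theorem~\ref{thm:nonlinear} shows that it cannot be dropped: some real valued problem has oblivious space $O(\log^2T)$ but needs space $\Omega(\sqrt{T/\log T})$ even when $\eta=1$. The negative result of~\cite{SSS23} for the ASA model concerned a search problem.

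\subsection{Additional Related Works}

Linear sketches themselves are vulnerable to adaptive attacks~\cite{HW13}. This does not conflict with Theorem~\ref{thm:upperIntro}, since our algorithm is not linear and keeps drawing new seeds. Combining multiplicative weights with private tests is due to Hardt and Rothblum~\cite{HR10}.

Dinur et al.~\cite{DSWZ23} proved space lower bounds for adaptive data analysis using encryption that resists joint leakage from many keys. Lemma~\ref{lem:extract} is in the same spirit, and uses the density-restoring partition of G\"o\"os, Pitassi, and Watson~\cite{GPW17}. Our tree of matrices is motivated by Raz's quadratic memory bound for learning parities~\cite{Raz16} and by the use of random subspaces in leakage-resilient cryptography~\cite{BKKV10}, although we use neither result. Theorem~\ref{thm:nonlinear} adapts the bounded-storage construction of~\cite{KMNS21}.

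\section{Preliminaries}

Space is measured in bits and includes the random seed. Logarithms and entropies are in base $2$. Two random variables are \emph{$\delta$-close} if their total variation distance is at most $\delta$.

\begin{definition}[Linear algorithm, following \cite{SSS23}]
A \emph{linear} algorithm with space $s$ draws a seed $r\in\{0,1\}^s$, and holds a state $v_r(\vec x)\in\{0,1\}^s$ after reading $\vec x$. Its response is an $s$-bit number $\Out(r,v_r(\vec x))$. There is an operation $+$ on $\{0,1\}^s$ such that
\[
v_r(\vec x\circ\vec y)=v_r(\vec x)+v_r(\vec y)
\]
whenever the concatenation $\vec x\circ\vec y$ has length at most $m$. Sampling, updating, adding and responding take $O(s)$ working space. On strings that are not reachable states, $+$ and $\Out$ may be arbitrary.
\end{definition}

\subsection{Preliminaries from Differential Privacy}

An algorithm is \emph{$(\eps,\delta)$-differentially private}~\cite{DMNS06} if changing one row of its database changes the probability $p$ of any event to at most $e^\eps p+\delta$. The property is preserved by post-processing. Adding Laplace noise $\mathrm{Lap}(b)$ to a quantity that one row can change by at most $1/k$ is $(1/(bk),0)$-private, and $\Pr[|\mathrm{Lap}(b)|>bt]=e^{-t}$.

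\begin{theorem}[Generalization \cite{DFHPRR15,BNSSSU16}]\label{thm:gen}
Let $\eps\in(0,1/3)$, $\delta\in(0,\eps/4)$ and $k\ge\eps^{-2}\log(4\eps/\delta)$. Suppose that an $(\eps,\delta)$-private algorithm receives i.i.d.\ samples $r_1,\dots,r_k$ from a distribution $\mathcal D$ and outputs a predicate $h$. Then $|\frac1k\sum_ih(r_i)-\E_{r\sim\mathcal D}h(r)|<18\eps$, except with probability at most $\delta/\eps$.
\end{theorem}

We also use a form of the sparse vector technique, which is an instance of the target charging of Cohen and Lyu~\cite{CL23}. We include a proof in order to fix the constants.

\begin{lemma}\label{lem:svt}
Let $\eps\le1$, $\delta\le1/e$, $B\ge\ln(1/\delta)$ and $\eps_0\le\eps/(32\sqrt{B\ln(1/\delta)})$. An analyst adaptively runs a bounded number of $(\eps_0,0)$-private tests, each with a positive or negative outcome, and stops by the $B$th positive outcome. Then the analyst's view is $(\eps,\delta)$-private.
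\end{lemma}

\begin{proof}
Fix the analyst's coins, and let $P,P'$ be the laws of the view on neighboring databases. Put $\lambda=4\ln(1/\delta)/\eps$ and $\kappa=64\lambda^2\eps_0^2$, so that $\kappa\le\ln(1/\delta)/B\le1$ and $\lambda\eps_0\le1/8$.

Consider a test that is positive with probability $p$ under $P'$. Let $1+u$ and $1+v$ be the likelihood ratios of its positive and negative outcomes. Then $|u|,|v|\le2\eps_0$ and $pu+(1-p)v=0$, so $(1-p)v^2=p|uv|\le4\eps_0^2p$. Since $(1+x)^\lambda\le1+\lambda x+\lambda^2x^2$ for $|\lambda x|\le1$,
\[
p(1+u)^\lambda e^{-\kappa}+(1-p)(1+v)^\lambda\le1+8\lambda^2\eps_0^2p-p\,e^{-\lambda\eps_0}(1-e^{-\kappa})\le1+\frac{\kappa p}8-\frac{\kappa p}4\le1 .
\]
Multiplying along the interaction gives $\E_{P'}[(P/P')^\lambda]\le e^{\kappa B}\le1/\delta$. By Markov's inequality, $\Pr_P[P/P'>e^\eps]\le e^{-(\lambda-1)\eps}/\delta\le\delta$.
\end{proof}

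\section{Adversarial Streaming without Advice}

Fix a linear algorithm $\AAA$ with space $s$. A \emph{threshold query} specifies a number $\theta$ and asks for
\[
\mu=\Pr_r\left[\Out(r,v_r(\vec x))\ge\theta\right],
\]
where $\vec x$ is the current stream and $r$ is a fresh seed. We show how to answer $Q=Ts$ adaptive threshold queries to within $1/4$. A binary search will then give a robust algorithm.

\subsection{A Generic Construction for the Plain Model}

The algorithm has levels $0,1,\dots,L$, and level $j$ makes a prediction $y_j$ of $\mu$. Level $0$ is just a stored number $y_0$. Every other level holds a \emph{pool} of $k$ copies of $\AAA$, with independent seeds $r_1,\dots,r_k$ that are drawn when the pool is created.

Write the current stream as $\vec x^{\,\rm old}\circ\vec x^{\,\rm new}$, split at the creation of the pool. Copy $i$ maintains $u_i=v_{r_i}(\vec x^{\,\rm new})$, but in general it does not know $\sigma_i^*=v_{r_i}(\vec x^{\,\rm old})$. Instead it has a distribution $w_i$ over $\{0,1\}^s$. At levels $1,\dots,L-1$ this distribution is initially uniform. The pool at level $L$ is created at time $0$ and is never replaced, and its $w_i$ is the point mass at the known state $\sigma_i^*$. For the current threshold $\theta$, define
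\[
f_i(\sigma)=\mathbf 1\{\Out(r_i,\sigma+u_i)\ge\theta\},\qquad
y_j=\frac1k\sum_{i=1}^k\E_{\sigma\sim w_i}f_i(\sigma),\qquad
\mu_j=\frac1k\sum_{i=1}^kf_i(\sigma_i^*).
\]
The quantity $\mu_j$ is used only in the analysis. By linearity, it is the fraction of the pool's seeds on which $\AAA$, run on the \emph{whole} stream, responds with at least $\theta$. We put $\mu_0=\mu$.

To \emph{push} a pool by $\lambda$ means to multiply each $w_i(\sigma)$ by $e^{\lambda f_i(\sigma)}$ and to renormalize each $w_i$. To push level $0$ by $\lambda$ means to add $\lambda$ to $y_0$. The distributions are never written down. A pool records $(\lambda,\theta,u_1,\dots,u_k)$ at each push, and these records determine them.

\begin{algorithm}[ht]
\caption{\texttt{RobustSketch}}
\textbf{Constants:} For a large absolute constant $C$, let $L=\lceil C\log(2Ts/\beta)\rceil$ and
\[
\gamma=\frac1{16L},\qquad B=\frac{25s}{\gamma^2},\qquad\eps=\frac\gamma{288},\qquad k=\left\lceil\frac{32L\sqrt{BL}}{\gamma\eps}\right\rceil .
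\]
Create a pool at each of the levels $1,\dots,L$. Feed each update to all current copies. On a threshold query, set $y_0\leftarrow0$ and do the following.
\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item\label{step:scan} For $j=0,\dots,L-1$ and $e\in\{\pm1\}$, test with fresh noise whether
\[
e\,(y_{j+1}-y_j)+\mathrm{Lap}(\gamma/L)\ge2\gamma .
\]
Stop at the first positive test. If there is none, answer the query with $y_0$.
\item If the test $(j,e)$ was positive, make a \emph{correction of type $j$}: push level $j$ by $e\gamma/2$ and push level $j+1$ by $-e\gamma/4$.
\item If level $L$ has been pushed $B$ times, or if $2^LB$ corrections have been made in total, FAIL.
\item Replace every pool that has been pushed $B$ times by a new pool. Return to Step~\ref{step:scan}.
\end{enumerate}
\end{algorithm}

\subsection{Analysis}

Call an execution of \texttt{RobustSketch} \emph{good} if every noise term is at most $\gamma$ in absolute value, and $|\mu_j-\mu|\le\gamma/16$ for every pool and every threshold query during its lifetime.

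\begin{lemma}\label{lem:good}
Against every adversary, the execution is good with probability at least $1-\beta/2$.
\end{lemma}

\begin{proof}
By the FAIL rule, there are at most $4L2^LB$ tests and at most $3\cdot2^LB$ pools. Each noise term exceeds $\gamma$ in absolute value with probability $e^{-L}$.

Number the pools in order of creation, and fix one of them. Regard its seeds as a database. Regard everything else, including the adversary and all the other pools, as an analyst. The database affects the analyst only through the tests that involve this pool. The analyst knows the stream, the thresholds, and the times and sizes of the pushes. Given these, the $i$th summand of the pool's prediction lies in $[0,1]$ and depends on $r_i$ alone. So each test is $(L/(\gamma k),0)$-private. Every positive test pushes the pool, and the pool is not accessed after $B$ pushes. By Lemma~\ref{lem:svt}, the analyst's view is $(\eps,e^{-L})$-private.

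For each $\nu\le Q$, the predicate $r\mapsto\mathbf 1\{\Out(r,v_r(\vec x))\ge\theta\}$ of the $\nu$th threshold query is a function of this view. (If there is no such query, take the zero predicate.) Its expectation is $\mu$, and its average over the database is $\mu_j$. By Theorem~\ref{thm:gen}, the two differ by at most $18\eps=\gamma/16$, except with probability $e^{-L}/\eps$.

The total failure probability is at most $(2/e)^L\poly(L,s,T)$, which is at most $\beta/2$ when $C$ is large.
\end{proof}

\begin{lemma}\label{lem:potential}
In a good execution, \texttt{RobustSketch} does not fail, and all its answers are within $1/4$ of $\mu$.
\end{lemma}

\begin{proof}
Define the nonnegative potentials
\[
\Phi_0=\tfrac12(y_0-\mu)^2,\qquad
\Phi_j=\frac1k\sum_{i=1}^k\ln\frac1{w_i(\sigma_i^*)}\quad(j\ge1),\qquad
\Psi=\sum_{j=0}^L2^j\Phi_j .
\]
We have $\Phi_L=0$, and $\Phi_j\le s$ for a new pool. Stream updates do not change $\Phi_1,\dots,\Phi_L$. Passing to a new threshold query raises $\Phi_0$ by at most $1/2$.

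A push by $\lambda$ changes $\ln(1/w_i(\sigma_i^*))$ by $\ln\E_{w_i}e^{\lambda f_i}-\lambda f_i(\sigma_i^*)$. By Hoeffding's lemma, this is at most $\lambda(\E_{w_i}f_i-f_i(\sigma_i^*))+\lambda^2/8$. So a push of level $j$ changes $\Phi_j$ by at most
\[
\lambda(y_j-\mu_j)+\lambda^2/2\ \le\ \lambda(y_j-\mu)+|\lambda|\gamma/16+\lambda^2/2 .
\]
This also holds for $j=0$, by expanding the square. At a correction of type $j$ we have $e(y_{j+1}-y_j)\ge\gamma$. When we add the bounds for its two pushes, the unknown $\mu$ cancels, and $\Psi$ changes by at most
\[
2^j\left(\frac{e\gamma}2(y_j-\mu)+\frac{5\gamma^2}{32}\right)+2^{j+1}\left(-\frac{e\gamma}4(y_{j+1}-\mu)+\frac{3\gamma^2}{64}\right)\le-\frac{2^j\gamma^2}4 .
\]

Fix any moment of the execution. Let $n_j$ be the number of corrections of type $j$ so far, and let $\Sigma=\sum_j2^jn_j$. A level $1\le j<L$ has been replaced at most $(n_{j-1}+n_j)/B$ times, and each replacement raised $\Psi$ by at most $2^js$. Replacements have therefore added at most $(3s/B)\Sigma\le\gamma^2\Sigma/8$ in total. The initial pools contribute at most $2^Ls$, and $Q\le2^L$. Hence
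\[
0\le\Psi\le2^Ls+\frac Q2+\frac{\gamma^2\Sigma}8-\frac{\gamma^2\Sigma}4,
\qquad\text{so}\qquad\Sigma\le\frac{12\cdot2^Ls}{\gamma^2}.
\]
It follows that $n_{L-1}\le24s/\gamma^2<B$ and $\sum_jn_j<2^LB$. So the algorithm does not fail.

When it answers, all the tests were negative, so $|y_{j+1}-y_j|\le3\gamma$ for every $j$. Since $y_L=\mu_L$, we get $|y_0-\mu|\le3\gamma L+\gamma/16<1/4$.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\AAA$ be a linear oblivious algorithm for a real valued function $g$, with space $s$, accuracy $\alpha$ and failure probability $1/10$. For all $T\ge1$ and $\beta\in(0,1)$, there is a robust algorithm for $g$ in the plain adversarial model that answers $T$ queries with accuracy $\alpha$ and failure probability $\beta$, using space
\[
O\left(s^{5/2}\log^8(2Ts/\beta)\right).
\]
\end{theorem}

\begin{proof}
To answer a query, run a binary search over the at most $2^s$ possible responses of $\AAA$. At a candidate $\theta$, ask \texttt{RobustSketch} the threshold query $\theta$. Keep the candidates that are at least $\theta$ if the answer is at least $1/2$, and the others otherwise. After at most $s$ steps, one candidate $z$ remains, and we output it.

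In a good execution, Lemma~\ref{lem:potential} gives
\[
\Pr_r[\Out(r,v_r(\vec x))\ge z]\ge1/4\qquad\text{and}\qquad\Pr_r[\Out(r,v_r(\vec x))\le z]\ge1/4 .
\]
For every $\vec x$, a fresh seed gives an inaccurate response with probability at most $1/10$. So there are accurate responses on both sides of $z$, and $z$ is accurate.

There are $L$ pools at any time, each with $k=O(\sqrt s\,L^{9/2})$ copies. Each copy stores $O(B)=O(sL^2)$ strings of $s$ bits. The total is $O(s^{5/2}L^{15/2})$. A prediction is computed by enumerating $\sigma\in\{0,1\}^s$ and recomputing the weight of each $\sigma$ from the records. Each test is a toss of a biased coin. Computing its bias to within $2^{-O(L)}$ takes floating point numbers of $O(s+L)$ bits, and changes the law of the whole execution by at most $\beta/2$.
\end{proof}

\begin{remark}
The proof uses only that the valid responses form an interval. So it also covers additive error, large approximation factors, and promise problems with two outcomes.
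\end{remark}

\section{Negative Results for the ASA Model}

Both negative results use the same attack, with different ways of encrypting its data. We allow the algorithm unlimited computation, and transitions that depend on the time. Its memory between updates is $S$ bits. Since the adversary is fixed, we may fix the algorithm's coins and assume that it is deterministic.

\subsection{The Fingerprinting Attack}\label{sec:fp}

We use a multi-scale variant of the attack of~\cite{HU14,SU15}. Let $T$ be a power of two, and let there be $N\ge C_0T$ users, for a large constant $C_0$. Put $\tau=4\sqrt{\ln N}$. A \emph{window} is a dyadic subinterval of $[T]$. All users are initially \emph{active}.

\medskip\noindent\fbox{\parbox{0.97\linewidth}{
In round $t=1,\dots,T$, the adversary does the following.
\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item Draw $p_t$ uniformly from $[-1,1]$, and draw independent bits $b_{i,t}\in\{\pm1\}$ with mean $p_t$. The \emph{plaintext} of user $i$ is $b_{i,t}$ if $i$ is active, and $0$ otherwise.
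\item Send an encryption of the plaintexts, after which $g$ equals $2$ plus the average plaintext. Query the algorithm. Let $a_t=1$ if the response is at least $2$, and $a_t=-1$ otherwise.
\item Give each active user the \emph{score} $a_t(b_{i,t}-p_t)$, and give the others score $0$. Deactivate every user whose score so far in some window $W\ni t$ exceeds $\tau\sqrt{|W|}$.
\end{enumerate}}}\medskip

The coins of the encryption are independent of the $p_t$ and the $b_{i,t}$. The adversary's \emph{record} consists of the past scores and the set of active users. By construction,
\begin{equation}\label{eq:cap}
\text{the score of a user in a window $W$ is always at most }\tau\sqrt{|W|}+2\le2\tau\sqrt{|W|}.
\end{equation}

\begin{lemma}\label{lem:fp}
If the algorithm has accuracy $1/100$ and failure probability $1/10$, then the expected total score is at least $T/2$.
\end{lemma}

\begin{proof}
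We first derive the standard fingerprinting identity (see~\cite{BSU17}). Fix the history before round $t$ and the coins of the encryption. Advice comes after the response, so $a_t$ is a function of the bits of the active users. Let $G(p)=\E[a_t\mid p_t=p]$. Differentiating the product measure gives
\[
(1-p^2)G'(p)=\E\Big[a_t\sum_{i\text{ active}}(b_{i,t}-p)\ \Big|\ p_t=p\Big].
\]
Integrating by parts shows that the expected score in round $t$ is $2\E[p_ta_t]$.

Next we show that few users are deactivated. Fix all the $p_t$ and any sequence $a\in\{\pm1\}^T$. Say that $a$ \emph{flags} user $i$ if the sum of $a_t(b_{i,t}-p_t)$ over some prefix of some window $W$ exceeds $\tau\sqrt{|W|}$. By Hoeffding's inequality, this has probability at most $N^2e^{-\tau^2/2}\le1/200$, independently for different users. So $a$ flags more than $N/100$ users with probability $e^{-\Omega(N)}$. We take a union bound over all $2^T$ sequences. Every deactivated user is flagged by the sequence that actually occurs. Hence, with probability $0.99$, at most $N/100$ users are ever deactivated.

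With probability $0.99$, also $|\frac1N\sum_ib_{i,t}-p_t|\le0.01$ for all $t$. So with probability $0.88$, every response is within $0.05$ of $2+p_t$. In that case $a_t$ is the sign of $p_t$ whenever $|p_t|>0.05$. Therefore $\E[p_ta_t]\ge1/2-2(0.05)^2-2(0.12)\ge1/4$.
\end{proof}

\subsection{Refreshing Secrets after Leakage}

Fix a prime $q\in[N^5,2N^5]$, and put $\F=\F_q$ and $\delta=18N^{-3/2}$. We view a randomized map $K$ between finite sets as a linear operator on densities. Densities and norms are taken with respect to the uniform probability measures. Let $U$ be the map that ignores its input and returns a uniform output.

\begin{definition}
For $h\ge2$, the map $K$ is \emph{$h$-mixing} if $K-U=K_1+K_2$ for linear operators with $\|K_1\|_{1\to1}\le9/q$ and $\|K_2\|_{2\to2}\le q^{-h}$.
\end{definition}

The next lemma says that a mixing map turns the secrets of most users into fresh ones, even after they have leaked jointly.

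\begin{lemma}\label{lem:extract}
Let $K$ be an $h$-mixing map on $\Omega$. Let $Z$ be a random variable that determines a set $J\subseteq[N]$. Let $X\in\Omega^J$ satisfy $\E|J|\cdot\log|\Omega|-H(X\mid Z)\le\sigma$, and let $X_i'=K(X_i)$, with independent coins. Then there is a set $C\subseteq J$, determined by $(Z,X)$, such that $\E|C|\le(\sigma+2)/h$ and
\[
(Z,C,X_C,X'_{J\setminus C})\quad\text{is $\delta$-close to}\quad(Z,C,X_C,\text{uniform}).
\]
\end{lemma}

If $J$ is fixed and $X$ is uniform, the hypothesis reads $I(X;Z)\le\sigma$.

\begin{proof}
Condition on $Z$, and let $\pi$ be the law of $X$. Put $D=q^{h/4}\ge2^h$. We partition the support of $\pi$ as in~\cite{GPW17}. Let $R$ be the part of the support not yet covered. Choose an inclusion-maximal set $C$, possibly empty, for which some value $x_C$ has $\pi(X_C=x_C\mid R)\ge(D/|\Omega|)^{|C|}$. Make $R\cap\{X_C=x_C\}$ the next part, and repeat.

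Let $A_l$, $R_l$ and $C_l$ be the $l$th part, remainder and set. The ratio between $\pi(A_l)$ and the uniform measure of $A_l$ is at least $\pi(R_l)D^{|C_l|}$. By the log-sum inequality,
\[
|J|\log|\Omega|-H(\pi)\ \ge\ h\sum_l\pi(A_l)|C_l|-\sum_l\pi(A_l)\log\frac1{\pi(R_l)} .
\]
The last sum is at most $\int_0^1\log(1/u)\,du<2$. Averaging over $Z$ gives the bound on $\E|C|$.

Now condition also on the part, which fixes $C$ and $X_C$. By maximality, for every $I\subseteq J\setminus C$ the density $f_I$ of $X_I$ is at most $D^{|I|}$. Expanding $K=U+K_1+K_2$ in every coordinate, the $L_1$ distance of $X'_{J\setminus C}$ from uniform is at most
\[
\sum_{\emptyset\ne I\subseteq J\setminus C}\ \sum_{I'\subseteq I}\left\|\left(K_1^{\otimes(I\setminus I')}\otimes K_2^{\otimes I'}\right)f_I\right\|_1 .
\]
If $|I'|\ge|I|/2$, apply the factors $K_2$ first and use their $L_2$ norm. The term is then at most $q^{-h|I|/2}D^{|I|}\le q^{-|I|/2}$. Otherwise, use $\|f_I\|_1=1$ and $\|K_2\|_{1\to1}\le3$. The term is then at most $(9/q)^{|I|/2}3^{|I|}=(9/\sqrt q)^{|I|}$. So the sum is at most $(1+18/\sqrt q)^N-1\le2\delta$.
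\end{proof}

We need three mixing maps. The first two are versions of the leftover hash lemma. The third has a \emph{quadratic} mixing parameter, and it is the source of the term $s^{5/2}$.

\begin{lemma}\label{lem:maps}
The following hold whenever the stated parameter is at least $2$.
\begin{enumerate}[label=(\alph*),itemsep=1pt,topsep=3pt]
\item For uniform $R\in\F^{d\times n}$, the map $\kappa\mapsto(R,R\kappa)$ on $\F^n$ is $(n-d)/2$-mixing.
\item For uniform $R\in\F^{a\times b}$ of rank $a$, the map $Y\mapsto RY$ on $\F^{b\times n}$ is $(b-a)/2$-mixing.
\item For independent uniform $W\in\F^{d\times\Delta}$ and $Y'\in\F^{\Delta\times n}$, the map $P\mapsto P+WY'$ on $\F^{d\times n}$ is $\Delta^2/2$-mixing.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the additive characters, indexed by vectors or matrices $\Gamma$. In (a) and (b) take $K_1=0$. By Parseval's identity, and Jensen's inequality in case (b),
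\[
\|(K-U)f\|_2^2\le\E_R\sum_{\Gamma\ne0}|\hat f(R^{\top}\Gamma)|^2 .
\]
In (a), each $R^\top\Gamma$ is uniform, so the right side is at most $q^{d-n}\|f\|_2^2$. In (b), the map $\Gamma\mapsto R^\top\Gamma$ is injective. A fixed nonzero matrix is in its image only if a fixed nonzero column of it lies in the row space of $R$. This has probability at most $q^{a-b}$, which proves (b).

For (c), let $G$ be the map that adds $xy^\top$ for independent uniform vectors $x,y$. Then $K=G^\Delta$. The eigenvalue of $G$ on the character $\Gamma$ is $\Pr_y[\Gamma y=0]=q^{-\operatorname{rank}\Gamma}$. Define
\[
\psi(t)=\prod_{j=1}^{\Delta}\frac{t-q^{-j}}{1-q^{-j}},\qquad K_1=G^\Delta-\psi(G),\qquad K_2=\psi(G)-U .
\]
The absolute values of the coefficients of $\psi(t)-t^\Delta$ sum to
\[
\prod_{j=1}^\Delta\frac{1+q^{-j}}{1-q^{-j}}-1\le e^{3/(q-1)}-1\le9/q .
\]
Since $\|G\|_{1\to1}=1$, this bounds $\|K_1\|_{1\to1}$. The operator $K_2$ vanishes on the characters of rank $0,1,\dots,\Delta$. On those of higher rank, its eigenvalue has absolute value at most $\prod_jq^{-j}/(1-q^{-j})\le2q^{-\Delta(\Delta+1)/2}\le q^{-\Delta^2/2}$.
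\end{proof}

\subsection{A Tight Negative Result for Linear Algorithms}

\begin{theorem}\label{thm:lower}
For every sufficiently large $s$ there is a function $g$ of the frequency vector of a turnstile stream, with values in $[1,3]$, such that the following hold. The domain size, the update magnitudes and the stream length are $\poly(s)$.
\begin{enumerate}[itemsep=1pt,topsep=3pt]
\item There is a linear oblivious algorithm for $g$ with space $s$, accuracy $1/100$ and failure probability $1/10$.
\item For all $T\ge1$ and $\eta\in\N\cup\{\infty\}$, every ASA algorithm for $g$ with $T$ queries, rate $\eta$, accuracy $1/100$ and failure probability $1/10$ uses space $\Omega(s\min\{\sqrt T,\eta s,s^{3/2}\}/\log^8s)$.
\end{enumerate}
\end{theorem}

\paragraph{The problem.}
Let $\Delta=\Theta(s/\log^3s)$ be a power of two, and put $N=\Delta^4$ and $n=(6\log\Delta+4)\Delta$. Each of the $N$ users owns $2n+1$ coordinates of the frequency vector. Modulo $q$, these form a key $\kappa_i\in\F^n$ and a message $(u_i,c_i)\in\F^n\times\F$. Let $\varphi:\F\to\{-1,0,1\}$ map $\pm1$ to $\pm1$ and everything else to $0$. Define
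\[
g=2+\frac1N\sum_{i=1}^N\varphi\left(c_i-\langle u_i,\kappa_i\rangle\right).
\]
Updates have magnitude less than $q$, and $m=Nn+2N(n+1)\Delta^3$. An oblivious algorithm samples $O(\log m)$ users, maintains their coordinates, and averages over them. It is linear, and it is accurate at all times by Hoeffding's inequality. Its space is $O(n\log m\log(mq))=O(\Delta\log^3s)$, which is at most $s$ for a suitable constant in $\Delta$. This proves the first item.

\paragraph{The encryption.}
For a small constant $c>0$, let $T_0$ be the largest power of two with
\[
T_0\le\min\{T,\ \Delta^3,\ (c\eta\Delta/\tau)^2\}.
\]
We run the attack of Section~\ref{sec:fp} for $T_0$ rounds. Put $\ell=\min\{T_0,\Delta/1024\}$. The windows of length at least $\ell$ form a binary tree of height $j^*\le3\log\Delta$. A node of height $j$ has length $2^j\ell$.

The adversary first inserts independent uniform keys. For each user and each node of height $j$, it then generates a secret matrix with $(2j+3)\Delta$ rows and $n+1$ columns. We write $Y$ for the last $2\Delta$ rows of such a matrix, and $P$ for the other rows. All coins are independent across users, and are tossed only when they are needed.
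\begin{itemize}[itemsep=1pt]
\item The matrix of the root is $(R\mid R\kappa_i)$, for a uniform $R$ with $n$ columns.
\item At an internal node, the left child gets $P$ and the right child gets $P+WRY$. Here $R$ is a fresh uniform $\Delta\times2\Delta$ matrix of rank $\Delta$, and $W$ is a fresh uniform matrix with $\Delta$ columns.
\item In the $t$th round of a leaf, the user's \emph{pad} is $P_t+\rho Y$. Here $P_t$ is the $t$th row of $P$, and $\rho$ is a fresh uniform nonzero row vector.
\end{itemize}
Every pad is a linear combination of rows of the root matrix, so it has the form $(u,\langle u,\kappa_i\rangle)$. The user's message is the pad, with the plaintext added to the last entry. In each round, the adversary inserts all the messages, queries, and deletes the messages. At the query, $g$ is $2$ plus the average plaintext, as required.

\paragraph{An idealized experiment.}
Let $v$ be a node of height $j$. Fix a set $J$ of users, the algorithm's memory, the adversary's record, and the matrices at $v$ of the users outside $J$. Draw the matrices at $v$ of the users in $J$ uniformly and independently, and run the rounds of $v$. The advice bits are supplied at the usual times by an arbitrary randomized oracle. The oracle sees these matrices and everything that has happened so far, but not the adversary's future coins. Let $V_j$ be the supremum, over all these choices, of the expected total score of $J$ in $v$.

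We will use the following observation.
\begin{quote}
$(*)$ Suppose that at the start of $v$, in the real attack or in the experiment at an ancestor of $v$, a random variable $Z$ determines all the fixed data above. Suppose that $Z$ and the matrices of $J$ are jointly $\xi$-close to a distribution in which these matrices are uniform given $Z$. Then the expected score of $J$ in $v$ is at most $V_j+4N|v|\xi$.
\end{quote}
Indeed, the rest of the history influences $v$ only through the advice. An oracle can sample that history from its conditional distribution given $Z$ and the matrices. So the conditional expected score is a function of $Z$ and the matrices, with absolute value at most $2N|v|$. For each $Z$, its average over uniform matrices is at most $V_j$.

\begin{lemma}\label{lem:leaf}
$V_0\le\ell/100$.
\end{lemma}

\begin{proof}
Consider the $t$th round of the leaf. Let $Z$ consist of the adversary's earlier coins in the leaf, the earlier pads of $J$, the rows $P_t$ of the users in $J$, and the advice so far. Then $Z$ determines the memory and the record. The earlier pads are masked by independent uniform rows of $P$. So everything in $Z$ apart from the advice is jointly independent of $Y_J$, and $I(Y_J;Z)\le\ell$.

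Apply Lemma~\ref{lem:extract} to the map $Y\mapsto\rho Y$, which is $\Delta/2$-mixing. We get a set $C$ with $\E|C|\le2(\ell+2)/\Delta$. Up to distance $\delta$, the pads of $J\setminus C$ are uniform given $(Z,C,Y_C)$ and the pads of the other users. All of these are independent of the bits of the current round. With uniform pads, the response is independent of the bits of $J\setminus C$ given the bias of the round, so these users have expected score zero. Hence the expected score of $J$ in this round is at most $2\E|C|+4N\delta\le1/100$.
\end{proof}

\begin{lemma}\label{lem:step}
For $j\ge1$ and $w=2^{j-1}\ell$,
\[
V_j\le2V_{j-1}+2\tau\sqrt w\left(\frac{2(w/\eta+3)}{\Delta}+\frac{2(S+3w)}{\Delta^2}\right)+8Nw\delta .
\]
\end{lemma}

\begin{proof}
By $(*)$, the left child contributes at most $V_{j-1}$. Let $\omega$ denote the adversary's coins in the left child, and let $\adv$ be the advice given there. The string $\adv$ has a fixed length, which is at most $\min\{w,w/\eta+1\}$. The variables $P_J$, $Y_J$ and $\omega$ are independent. The execution of the left child is determined by $Z_1=(P_J,\omega,\adv)$. In particular, $Z_1$ determines its signs $a\in\{\pm1\}^w$ and its final memory $M$.

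\emph{Leakage on $Y$.} Only the advice carries information about $Y_J$, so $I(Y_J;Z_1)\le w/\eta+1$. Apply Lemma~\ref{lem:extract} to the map $Y\mapsto Y'=RY$. We get a set $C_1$ with
\[
\E|C_1|\le2(w/\eta+3)/\Delta .
\]
Let $J_1=J\setminus C_1$. At a cost of $\delta$ in distance, we replace $Y'_{J_1}$ by matrices that are uniform given $(Z_1,C_1,Y_{C_1})$. After this replacement, the right-child matrices of $J_1$ are obtained from $P_{J_1}$ by the map of Lemma~\ref{lem:maps}(c), with independent coins.

\emph{Leakage on $P$.} Let $Z_2=(\omega,\adv,a,M,C_1,Y_{C_1})$. Since $(\omega,Y_J)$ is independent of $P_J$,
\[
I(P_J;Z_2)\le H(\adv,a,M,C_1)\le2w+S+(\E|C_1|+1)\log(N+1)\le S+3w-2 .
\]
The last step holds for large $\Delta$, because $w\ge\Delta/1024$ whenever there is an internal node. Let $\Omega$ be the set of possible values of one matrix $P$. By the chain rule and $H(P_{C_1}\mid Z_2)\le\E|C_1|\cdot\log|\Omega|$,
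\[
\E|J_1|\cdot\log|\Omega|-H(P_{J_1}\mid Z_2,P_{C_1})\le I(P_J;Z_2).
\]
So we may apply Lemma~\ref{lem:extract} to $P_{J_1}$, with side information $(Z_2,P_{C_1})$ and $h=\Delta^2/2$. We get a set $C_2\subseteq J_1$ with
\[
\E|C_2|\le2(S+3w)/\Delta^2 .
\]
This set is a function of $(Z_1,C_1,Y_{C_1})$. So it is also defined without the replacement, and has the same law there.

\emph{The right child.} Put $J_2=J_1\setminus C_2$. Let $Z$ consist of $(Z_2,P_{C_1},C_2,P_{C_2})$ and the right-child matrices of all users outside $J_2$. After the replacement, the latter matrices are computed from the former tuple using independent coins. Hence the right-child matrices of $J_2$ are $\delta$-close to uniform given $Z$. Without the replacement, the distance is at most $2\delta$.

The variable $Z$ determines $J_2$ and the memory, and it determines the record through $(\omega,a)$. By $(*)$, the expected score of $J_2$ in the right child is at most $V_{j-1}+8Nw\delta$. By~\eqref{eq:cap}, each user of $C_1\cup C_2$ scores at most $2\tau\sqrt w$ there.
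\end{proof}

\begin{proof}[Proof of the second item of Theorem~\ref{thm:lower}]
Divide the inequality of Lemma~\ref{lem:step} by $2w$ and sum over $j$. The sums of $\sqrt w$ and of $1/\sqrt w$ are geometric, with $\Delta/1024\le w\le T_0$. Together with Lemma~\ref{lem:leaf}, this gives
\[
\frac{V_{j^*}}{T_0}\le\frac1{100}+O(\tau)\left(\frac{\sqrt{T_0}}{\eta\Delta}+\frac1\Delta+\frac S{\Delta^{5/2}}+\frac{\sqrt{T_0}}{\Delta^2}\right)+O(j^*N\delta)\le\frac1{10}+O\left(\frac{\tau S}{\Delta\sqrt{T_0}}\right).
\]
The second inequality uses the choice of $T_0$, with $c$ small and $\Delta$ large.

No advice is given while the keys are inserted, so the memory at the end of that phase has at most $S$ bits of information about them. The root matrix has at most $n-\Delta$ rows. By Lemmas~\ref{lem:maps}(a) and~\ref{lem:extract}, there is a set $C$ with $\E|C|\le2(S+2)/\Delta$ outside which the root matrices are $\delta$-close to uniform, given the memory, $C$, and the root matrices of $C$. By Lemma~\ref{lem:fp}, \eqref{eq:cap} and $(*)$,
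\[
\frac{T_0}2\le2\tau\sqrt{T_0}\cdot\frac{2(S+2)}\Delta+V_{j^*}+4NT_0\delta .
\]
Therefore $S=\Omega(\Delta\sqrt{T_0}/\tau)$. The theorem follows on substituting $\Delta=\Theta(s/\log^3s)$ and $\tau=\Theta(\sqrt{\log s})$.
\end{proof}

\subsection{A Negative Result for Non-Linear Algorithms}

Without linearity, the stream can replace every key after every query. This erases what the advice has revealed.

\begin{theorem}\label{thm:nonlinear}
For every sufficiently large $T$ there is a function $g$ with values in $[1,3]$, with domain size and stream length $\poly(T)$, that has an oblivious algorithm with space $O(\log^2T)$, but needs space $\Omega(\sqrt{T/\log T})$ in the ASA model with $T$ queries and $\eta=1$. Both statements are for accuracy $1/100$ and failure probability $1/10$.
\end{theorem}

\begin{proof}
We may assume that $T$ is a power of two and that $S\le\sqrt T$. Let $N=T^2$. Each user has registers $\kappa\in\F^5$ and $k,k',e,y\in\F$, initially zero. An update names a user and one of the following instructions.
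\begin{itemize}[itemsep=0pt,topsep=3pt]
\item \textsf{load}$(\kappa')$: set $\kappa\leftarrow\kappa'$.
\item \textsf{hash}$(\rho)$: set $k\leftarrow\langle\rho,\kappa\rangle$.
\item \textsf{entry}$(x,x',e')$: if $k=x$, set $(k',e)\leftarrow(x',e')$.
\item \textsf{cipher}$(c)$: set $y\leftarrow c-e$ and $k\leftarrow k'$.
\end{itemize}
Let $g=2+\frac1N\sum_i\varphi(y_i)$. Simulating $O(\log T)$ random users gives the oblivious algorithm.

The adversary loads a uniform $\kappa_i$ for every user, and then hashes each with a uniform $\rho_i$. In each round of the fingerprinting attack, it sends the $q$ entries of a fresh uniform table $\pi_i:\F\to\F^2$ for every user. After all the tables, it sends the ciphertexts $c_i=e_i+(\text{plaintext of }i)$ and queries.

By Lemmas~\ref{lem:maps}(a) and~\ref{lem:extract}, there is a set $C$ with $\E|C|\le(S+2)/2$ outside which the pairs $(\rho_i,k_i)$ are $\delta$-close to uniform, given the memory after loading, $C$, and $\kappa_C$. Put $J=[N]\setminus C$. Let $Z_t$ consist of $C$, the current keys $k_C$, the record, and the memory at the start of round $t$, taken just before the advice bit of the previous round is delivered. We claim that $k_J$ is $\delta_t$-close to uniform given $Z_t$, where $\delta_t=\delta+(t-1)\sqrt{S/q}$. This holds for $t=1$.

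For the inductive step, we pay $\delta_t$ and take $k_J$ to be exactly uniform. Fix $Z_t$ and the tables of $C$. Let $M^0$ and $M^1$ be the memories after the tables, for the two values of the advice bit. They are functions of $\pi_J$ alone. For any $k_J$, the $q$ shifts $k_J+(x,\dots,x)$ select disjoint, and hence independent, entries of the tables. Averaging over the shifts gives
\[
I\left((\pi_i(k_i))_{i\in J};M^0,M^1\mid k_J\right)\le2S/q .
\]
By Pinsker's inequality, the new keys and pads of $J$ are $\sqrt{S/q}$-close to uniform given $(k_J,M^0,M^1)$. The advice bit is a function of the earlier stream, so it is independent of the tables given $(Z_t,k_J)$. We may therefore condition on it too.

With uniform keys and pads, the new keys of $J$ are independent of $Z_{t+1}$, which proves the claim. Moreover, the ciphertexts of $J$ are then independent of their bits. So the expected score of $J$ in round $t$ is at most $4N\delta_{t+1}=o(1)$. By Lemma~\ref{lem:fp} and~\eqref{eq:cap}, we get $T/2\le\tau\sqrt T(S+2)+o(T)$, and the theorem follows.
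\end{proof}

\end{document}
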